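\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Zero Measure Spectrum by Counting Eigenvalues]{Zero Measure Spectrum for Multi-Frequency Operators by Counting Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chaika, Damanik, Fillman, and Gohlke proved that, over almost every translation of the two-dimensional torus, each continuous sampling function is a uniform limit of finitely valued ones whose Schr\"odinger operators have Cantor spectrum of zero Lebesgue measure. We give a short proof that uses neither continued fraction algorithms nor the Boshernitzan criterion. It combines Kotani's theorem with a count of the eigenvalues of finite matrices. The proof works in every dimension and for every Diophantine translation, and it shows that any non-constant step function produces such a spectrum.
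\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with the Lebesgue measure of the spectrum of a Schr\"odinger operator whose potential is obtained by sampling a finitely valued function along the orbit of a torus translation.

For a bounded sequence $V:\Z\to\R$, let $H_V$ be the operator in $\ell^2(\Z)$ given by
\[
[H_V\psi](k)=\psi(k+1)+\psi(k-1)+V(k)\psi(k).
\]
Let $d\in\N$, let $\alpha\in\TT^d=\R^d/\Z^d$ generate a minimal translation, and let $g:\TT^d\to\R$ be bounded and measurable. The potentials of interest are
\[
V_\omega(k)=g(\omega+k\alpha),\qquad \omega\in\TT^d.
\]
For Lebesgue almost all $\omega$, the operators $H_{V_\omega}$ have one and the same spectrum, which we denote by $\Sigma_{\alpha,g}$. We use the following terminology from \cite{CDFG22}.

\begin{defin}
Let $\mathcal{E}(\TT^d)$ consist of the measurable functions $\TT^d\to\R$ with finite range; these are the \emph{elementary} functions. A family of elementary functions is \emph{ample} if every $f\in C(\TT^d)$ is a $\|\cdot\|_\infty$-limit of members of the family.
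\end{defin}

Damanik and Lenz \cite{DL06a,DL06b} showed that for $d=1$ and irrational $\alpha$, the elementary functions with zero-measure Cantor spectrum form an ample family. Chaika, Damanik, Fillman, and Gohlke \cite{CDFG22} obtained the same conclusion for $d=2$ and almost every $\alpha$, and asked about larger $d$. Their argument starts from the S-adic codings of \cite{BST23,FN20}, whose construction depends on the ergodic theory of a multi-dimensional continued fraction algorithm. They verify the Boshernitzan criterion for these codings and then invoke \cite{DL06a}, by which the Lyapunov exponent vanishes on the spectrum. A theorem of Kotani \cite{K89} then shows that the spectrum is a null set.

Of these ingredients we keep only Kotani's theorem. We allow the Lyapunov exponent to be positive on part of the spectrum and show directly that this part is small. No special coding is needed for that, and a partition of the torus into boxes will do.

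Call $g:\TT^d\to\R$ a \emph{step function} if there is a partition of $\TT$ into finitely many half-open arcs $[b,b')$ such that $g$ is constant on every product of $d$ of these arcs. Call $\alpha\in\TT^d$ \emph{Diophantine} if there are $\gamma>0$ and $\tau\in\N$ with
\begin{equation}\label{e.dc}
\dist(h\cdot\alpha,\Z)\ge\gamma|h|^{-\tau}\qquad\text{for all }h\in\Z^d\setminus\{0\}.
\end{equation}
Such an $\alpha$ generates a minimal translation, and almost every $\alpha$ is Diophantine (take $\tau=d+1$ and apply the Borel--Cantelli lemma).

\begin{thm}\label{t.main}
Let $d\in\N$ and let $\alpha\in\TT^d$ be Diophantine. For every non-constant step function $g$, the spectrum $\Sigma_{\alpha,g}$ is a Cantor set of zero Lebesgue measure. Consequently,
\[
\mathcal{Z}_\alpha=\{g\in\mathcal{E}(\TT^d):\Sigma_{\alpha,g}\text{ is a Cantor set of zero Lebesgue measure}\}
\]
is ample. In particular, $\mathcal{Z}_\alpha$ is ample for Lebesgue almost every $\alpha\in\TT^d$.
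\end{thm}

\begin{rem}
(a) For $d=2$, the last assertion is the main theorem of \cite{CDFG22}. As in that paper, the conclusion survives when $g$ is replaced by $\lambda g$ with $\lambda\neq0$.

(b) Here is the idea. An energy $E$ in the spectrum comes with a bounded solution that attains its maximum at the origin. If the Lyapunov exponent at $E$ is positive, some word of length $n$ has a very large transfer matrix and occurs, on both sides of the origin, within a distance polynomial in $n$. The solution has to be very small somewhere along each occurrence. Cutting it off at these two places shows that $E$ is very close to an eigenvalue of a finite matrix, and only polynomially many such eigenvalues are available.

(c) The closest earlier argument is due to Avila, Damanik, and Zhang \cite[Section~3]{ADZ14}. For codings of Diophantine translations by boxes, they proved the weaker statement that the density of states measure is singular. The plan of playing Kotani's theorem against polynomial complexity and polynomial recurrence is theirs, and the geometric facts in Section~\ref{s.tori} are essentially in their paper. What we add is that the plan can be carried out at every energy in the spectrum with positive exponent, so that it controls the spectrum itself. We also replace their analysis of contracted directions as functions of the energy by a Wronskian identity and an eigenvalue count.

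(d) Non-uniformly hyperbolic energies of finitely valued potentials were also estimated, by means of generalized eigenfunctions, by Zhiyuan Zhang \cite{Z17}, who studied the measure of the spectrum at large coupling.
\end{rem}

Section~\ref{s.prelim} fixes notation and states the two classical theorems that we quote. Section~\ref{s.crit} contains the counting argument, and Section~\ref{s.tori} checks its hypotheses for step functions. Theorem~\ref{t.main} is deduced in Section~\ref{s.proof}. Section~\ref{s.ext}, which is not needed for the theorem, discusses frequencies that are not Diophantine.

\section{Preliminaries}\label{s.prelim}

\subsection{Words and Transfer Matrices}

A \emph{word of $V$} of length $n$ is a block $V(j+1)\cdots V(j+n)$ with $j\in\Z$. The number of distinct words of $V$ of length $n$ is denoted by $p_V(n)$. For a word $w=w_1\cdots w_n$ and $E\in\R$, set
\[
A_w(E)=\begin{bmatrix}E-w_n&-1\\1&0\end{bmatrix}\cdots\begin{bmatrix}E-w_1&-1\\1&0\end{bmatrix}.
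\]
This matrix sends $(u(1),u(0))^\top$ to $(u(n+1),u(n))^\top$ whenever
\begin{equation}\label{e.eve}
u(k+1)+u(k-1)+w_ku(k)=Eu(k),\qquad 1\le k\le n.
\end{equation}
We write $J_w$ for the symmetric tridiagonal $n\times n$ matrix with diagonal $w$ and with ones next to the diagonal.

\subsection{The Theorems of Pastur and Kotani}

Let $\alpha$ generate a minimal, hence ergodic, translation and let $g\in\mathcal{E}(\TT^d)$. Put $w(n,\theta)=g(\theta+\alpha)\cdots g(\theta+n\alpha)$, a word of length $n$. The \emph{Lyapunov exponent} is
\begin{equation}\label{e.le}
L(E)=\inf_{n\ge1}\frac1n\int_{\TT^d}\log\|A_{w(n,\theta)}(E)\|\,d\theta\ \ge 0;
\end{equation}
by subadditivity, the infimum is also the limit as $n\to\infty$. The next two results hold over any invertible ergodic transformation.

\begin{thm}[Pastur \cite{P80}]\label{t.pastur}
The almost sure spectrum $\Sigma_{\alpha,g}$ is a non-empty compact set without isolated points.
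\end{thm}

\begin{thm}[Kotani \cite{K89}]\label{t.kotani}
For finitely valued $g$, either $V_\omega$ is periodic for almost every $\omega$, or $L(E)>0$ for Lebesgue almost every $E\in\R$.
\end{thm}

Kotani's theorem gives no information on the size of $\Sigma_{\alpha,g}\cap\{L>0\}$. For general aperiodic minimal subshifts the corresponding set can have positive measure \cite{ADZ14}.

\subsection{Bounded Solutions}

The following fact is well known; compare \cite{J86}. We include a proof.

\begin{lem}\label{l.bounded}
Let $V$ take finitely many values and let $E\in\sigma(H_V)$. There are $W:\Z\to\R$, all of whose words are words of $V$, and $u:\Z\to\C$ such that
\[
H_Wu=Eu\ \text{ pointwise},\qquad u(0)=1=\|u\|_\infty.
\]
\end{lem}

\begin{proof}
For $\eta>0$, the resolvent $G=(H_V-E-i\eta)^{-1}$ has norm $1/\eta$ and a symmetric matrix, so Schur's test gives $\sup_j\sum_k|G(j,k)|\ge1/\eta$. Hence there is a finitely supported $\phi$ with $\|\phi\|_\infty\le1$ for which $\psi=G\phi$ satisfies $\|\psi\|_\infty\ge1/(2\eta)$. Then
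\[
\|(H_V-E)\psi\|_\infty=\|\phi+i\eta\psi\|_\infty\le3\eta\|\psi\|_\infty.
\]
Since $\psi\in\ell^2(\Z)$, the function $|\psi|$ has a maximum at some site $j$. Let $W$ and $u$ be pointwise limits of $V(\cdot+j)$ and $\psi(\cdot+j)/\psi(j)$ along a common sequence $\eta\to0$.
\end{proof}

\section{A Counting Criterion}\label{s.crit}

In this section $V$ is a single sequence with finitely many values.

\begin{defin}
For $s\in\N$, let $\calG_s(V)$ be the set of $E\in\R$ for which the following holds for infinitely many $n$: every word of $V$ of length $n^s$ contains a subword $w$ of length $n$ with $\|A_w(E)\|\ge e^{\sqrt n}$.
\end{defin}

\begin{thm}\label{t.crit}
Suppose that $p_V(n)\le Cn^d$ for all $n\ge1$. Then $\sigma(H_V)\cap\calG_s(V)$ has zero Lebesgue measure for every $s\in\N$.
\end{thm}

The proof uses reduction of order to show that a large transfer matrix forces a bounded solution to be small somewhere.

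\begin{lem}\label{l.small}
If $u:\{0,\dots,n+1\}\to\C$ solves \eqref{e.eve} and $|u|\le1$, then
\[
\min_{0\le k\le n+1}|u(k)|^2\le\frac{4n}{\|A_w(E)\|}.
\]
\end{lem}

\begin{proof}
We may assume that $\delta=\min|u|$ is positive. Let $v$ be any solution of \eqref{e.eve} with $|v(0)|^2+|v(1)|^2=1$. The Wronskian $D=v(k+1)u(k)-v(k)u(k+1)$ does not depend on $k$, and taking $k=0$ gives $|D|\le\sqrt2$. Summing the identity
\[
\frac{v(k+1)}{u(k+1)}-\frac{v(k)}{u(k)}=\frac{D}{u(k)u(k+1)},
\]
we find, for $1\le k\le n+1$,
\[
|v(k)|\le\left|\frac{v(k)}{u(k)}\right|\le\frac1\delta+\frac{\sqrt2\,n}{\delta^2}\le\frac{(1+\sqrt2)n}{\delta^2}.
\]
The cases $k=n$ and $k=n+1$ give $\|A_w(E)\|\le(2+\sqrt2)n\delta^{-2}\le4n\delta^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.crit}]
Put $\varepsilon_n=2\sqrt n\,e^{-\sqrt n/2}$. Let $\Lambda_n$ be the set of all eigenvalues of all matrices $J_w$, where $w$ runs over the words of $V$ of length at most $2n^s+3$. Then
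\[
\#\Lambda_n\le\sum_{\ell=1}^{2n^s+3}\ell\,p_V(\ell)\le C(2n^s+3)^{d+2},
\qquad\text{so}\qquad
\sum_{n\ge1}\varepsilon_n\,\#\Lambda_n<\infty.
\]
By the Borel--Cantelli lemma, it is enough to show that every $E\in\sigma(H_V)\cap\calG_s(V)$ satisfies
\begin{equation}\label{e.close}
\dist(E,\Lambda_n)\le2\varepsilon_n\qquad\text{for infinitely many }n.
\end{equation}

Take $W$ and $u$ from Lemma~\ref{l.bounded}, and let $n$ be as in the definition of $\calG_s(V)$. The restrictions of $W$ to $[-n^s-1,-2]$ and to $[2,n^s+1]$ are words of $V$ of length $n^s$. Each of them therefore contains a subword of length $n$ whose transfer matrix has norm at least $e^{\sqrt n}$. Applying Lemma~\ref{l.small} to $u$ along these two subwords, we obtain sites $a,b$ with
\[
-n^s-2\le a<0<b\le n^s+2,\qquad |u(a)|\le\varepsilon_n,\qquad |u(b)|\le\varepsilon_n.
\]
Let $w=W(a+1)\cdots W(b-1)$, which is a word of $V$ of length at most $2n^s+3$, and let $\tilde u=(u(a+1),\dots,u(b-1))^\top$. The eigenvalue equation for $u$ shows that $(J_w-E)\tilde u$ consists only of the two boundary terms $-u(a)$ and $-u(b)$. Thus
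\[
\|(J_w-E)\tilde u\|_2\le2\varepsilon_n,\qquad\text{while}\qquad\|\tilde u\|_2\ge|u(0)|=1.
\]
As $J_w$ is self-adjoint, it has an eigenvalue within $2\varepsilon_n$ of $E$. This proves \eqref{e.close}.
\end{proof}

\begin{rem}
Since $\sum_n\varepsilon_n^t\,\#\Lambda_n<\infty$ for every $t>0$, the set $\sigma(H_V)\cap\calG_s(V)$ even has Hausdorff dimension zero.
\end{rem}

\section{Diophantine Toral Translations}\label{s.tori}

We now check that Theorem~\ref{t.crit} covers every energy with positive Lyapunov exponent.

\begin{prop}\label{p.tori}
Let $\alpha\in\TT^d$ be Diophantine and let $g$ be a step function built from $m$ arcs. There is $s\in\N$ such that, for every $\omega\in\TT^d$,
\[
p_{V_\omega}(n)\le(mn)^d\ \text{ for all }n\ge1,\qquad\text{and}\qquad\{E:L(E)>0\}\subseteq\calG_s(V_\omega).
\]
\end{prop}

The Diophantine condition enters through a standard hitting time estimate.

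\begin{lem}\label{l.dense}
If $\alpha$ is Diophantine, there is $s\in\N$ such that for all large $n$,
\begin{equation}\label{e.dense}
\begin{gathered}
\text{for every $\theta\in\TT^d$, the set $\{\theta+k\alpha:1\le k\le n^s-n\}$}\\
\text{meets every open cube of side $n^{-d-1}$.}
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Let $\delta=n^{-d-1}$. Since $\theta$ is arbitrary, it suffices to treat the cube $(0,\delta)^d$. Fix $\varphi\in C_c^\infty((0,1)^d)$ with integral one, and let $r=\tau+d+1$. The function $\varphi_\delta(x)=\delta^{-d}\varphi(x/\delta)$, regarded as a function on $\TT^d$, is supported in the cube and has mean one. For $h\neq0$, its Fourier coefficients obey $|\widehat\varphi(\delta h)|\le C_1(\delta|h|)^{-r}$, while \eqref{e.dc} gives $|\sum_{k=1}^Ne^{2\pi ikh\cdot\alpha}|\le|h|^\tau/(2\gamma)$. Therefore
\[
\Big|\sum_{k=1}^N\varphi_\delta(\theta+k\alpha)-N\Big|\le\frac{C_1}{2\gamma}\,\delta^{-r}\sum_{h\ne0}|h|^{-d-1}=C_2\,n^{(d+1)r},
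\]
with $C_2$ independent of $n$, $N$, and $\theta$. Take $s=(d+1)r+1$ and $N=n^s-n$. For large $n$ the right-hand side is less than $N$, so some term $\varphi_\delta(\theta+k\alpha)$ is non-zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.tori}]
Let $B\subset\TT$ be the set of the $m$ endpoints of the arcs. For $1\le i\le d$, cut the $i$-th coordinate circle at the points $b-k\alpha_i$, where $b\in B$ and $1\le k\le n$. This divides $\TT^d$ into at most $(mn)^d$ half-open boxes, and $\theta\mapsto w(n,\theta)$ is constant on each box. The bound on $p_{V_\omega}(n)$ follows.

Now let $L(E)>0$. With $K=\log(|E|+\|g\|_\infty+2)$, we have $\log\|A_{w(n,\theta)}(E)\|\le Kn$ for all $\theta$. The boxes of volume less than $n^{-d-1}$ have total volume at most $m^d/n$, so they contribute at most $m^dK$ to the integral in \eqref{e.le}. For large $n$, the other boxes therefore contribute at least
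\[
nL(E)-m^dK\ge\sqrt n.
\]
Hence there is a box $Q$ of volume at least $n^{-d-1}$ on which $w(n,\cdot)$ equals a word $w$ with $\|A_w(E)\|\ge e^{\sqrt n}$. No side of $Q$ is longer than one, so every side has length at least $n^{-d-1}$.

Take $s$ from Lemma~\ref{l.dense}. Any word of $V_\omega$ of length $n^s$ has the form $w(n^s,\theta)$. By \eqref{e.dense}, $\theta+k\alpha\in Q$ for some $1\le k\le n^s-n$, and then $w$ occupies the positions $k+1,\dots,k+n$ of $w(n^s,\theta)$. Thus $E\in\calG_s(V_\omega)$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $g$ be a non-constant step function. No $V_\omega$ is periodic. Indeed, if $q$ were a period, then $g$ would be constant on $\{\omega+kq\alpha:k\in\Z\}$. This set is dense, and each value of $g$ is attained on a non-empty open set, so $g$ would be constant. By Theorem~\ref{t.kotani}, the set $\{L=0\}$ has zero Lebesgue measure.

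Choose $\omega$ with $\sigma(H_{V_\omega})=\Sigma_{\alpha,g}$. Proposition~\ref{p.tori} and Theorem~\ref{t.crit} show that $\Sigma_{\alpha,g}\cap\{L>0\}$ has zero Lebesgue measure as well. So $\Sigma_{\alpha,g}$ is a compact null set, and hence is nowhere dense. By Theorem~\ref{t.pastur}, it is a Cantor set.

Finally, let $f\in C(\TT^d)$. For $m\ge2$, divide $\TT^d$ into $m^d$ half-open cubes of side $1/m$, and let $g_m$ be equal on each cube to the value of $f$ at its center. If $g_m$ happens to be constant, increase it by $1/m$ on one cube. Then $g_m\in\mathcal{Z}_\alpha$, and $\|g_m-f\|_\infty\to0$ by uniform continuity. Thus $\mathcal{Z}_\alpha$ is ample.
\end{proof}

\section{A Discussion of Other Frequencies}\label{s.ext}

The proof uses only two properties of $\alpha$: minimality, and the validity of \eqref{e.dense} for some $s$ and infinitely many $n$. On the circle, both hold for all irrational numbers.

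\begin{prop}
For $d=1$, the conclusions of Theorem~\ref{t.main} hold for every irrational $\alpha$.
\end{prop}

\begin{proof}
There are reduced fractions $p/q$ with $q$ arbitrarily large and $|\alpha-p/q|<q^{-2}$. For $1\le k\le q$, the point $\theta+k\alpha$ lies within $1/q$ of $\theta+kp/q$, and the latter points are equally spaced. Hence the former points meet every open arc of length $4/q$. If $n=\lfloor\sqrt q/2\rfloor$ and $q$ is large, then $n^{-2}\ge4/q$ and $q\le n^3-n$. So \eqref{e.dense} holds with $s=3$ for infinitely many $n$.
\end{proof}

No condition is placed on the points of discontinuity here. This removes the rationality assumption from the result of \cite{DL06b}, as requested in \cite[Problem~8]{D07}.

For $d\ge2$, our argument does not cover those minimal translations for which \eqref{e.dense} fails at all large scales, whatever the value of $s$. It also says nothing about the existence of natural codings that satisfy the Boshernitzan criterion. That is a separate result of \cite{CDFG22} for $d=2$, and is conjectured there for $d=3$.

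\end{document}
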